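# Clifford theory for simple modules over Lie algebras and Lie superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be any simple module over any finite-dimensional Lie algebra, and let $E$ be a finite-dimensional module. We prove that $E\otimes L$ has essential socle, and that it has a finite filtration whose factors are simple or of smaller Gelfand–Kirillov dimension. This answers a question of Chen, Coulembier and Mazorchuk. We also prove the conjecture of Mackaay, Mazorchuk and Miemietz that tensoring defines an equivalence relation on simple modules. We deduce a Clifford theory for all finite-dimensional Lie superalgebras. A main step is that, for any algebraic Lie algebra, the localized Harish-Chandra bimodules over a primitive quotient form a finite tensor category.

## 1. Introduction

The ground field $k$ is algebraically closed of characteristic zero. Lie algebras and superalgebras are finite-dimensional, and $E,F$ always denote finite-dimensional modules. Simple modules are arbitrary.

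Let $\mathfrak s$ be a Lie superalgebra with even part $\mathfrak g$, and put $\ell=2^{\dim\mathfrak s_1}$. Letzter [Le] studied extensions and injective hulls of simple $\mathfrak s$-modules through the finite ring extension $U(\mathfrak g)\subset U(\mathfrak s)$. His lying-over theorems concern annihilators. For example, a prime of either ring lies directly over, or directly under, at most $\ell$ primes of the other [Le, 4.3].

For the simple modules themselves, it has been unknown in general whether a simple $\mathfrak s$-module contains any simple $\mathfrak g$-module. Every simple $\mathfrak s$-module embeds, over $\mathfrak g$, in some $E\otimes L$ with $L$ simple. So the problem is to understand $E\otimes L$.

### Previous results

* Kostant [Ko] raised the question whether $E\otimes L$ has finite length. Stafford [St] showed that it need not, already for $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$.
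* Chen, Coulembier and Mazorchuk [CCM, Q2] asked, for an arbitrary Lie algebra, whether its socle is essential. They proved this for reductive algebras of type A, and applied it to superalgebras with such an even part. Superalgebras of type I were treated by Chen and Mazorchuk [CM].
* Mackaay, Mazorchuk and Miemietz [MMM] proved that the socle is essential when $\mathfrak g$ is semisimple and $L$ is holonomic, and in some further special cases. They conjectured that, for semisimple $\mathfrak g$, the relation $\sim$ defined below is an equivalence relation. They proved this in type A.

### New results

For simple modules $K,L$, write $K\sim L$ if $K$ is a quotient of $F\otimes L$ for some $F$.

**Theorem A.** *Let $\mathfrak g$ be any Lie algebra, and let $L$ be a simple $\mathfrak g$-module of Gelfand–Kirillov (GK) dimension $d$.*

1. *The socle of $E\otimes L$ is essential and has length at most $(\dim E)^2$.*
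2. *The module $E\otimes L$ has a finite filtration in which each factor either has GK dimension less than $d$ or is a simple module $K\sim L$.*
3. *The relation $\sim$ is an equivalence relation. Moreover, $K\sim L$ if and only if $K$ embeds in some $F\otimes L$.*

By (2), the "strange subquotients" of $E\otimes L$ considered in [MMM] do not exist.

Modules over $\mathfrak s$ are $\mathbb Z/2$-graded, with even morphisms. Define $\sim$ for them in the same way.

**Theorem B.** *Let $\mathfrak s$ be any Lie superalgebra, with even part $\mathfrak g$.*

1. *Every simple $\mathfrak s$-module has an essential $\mathfrak g$-socle, of length at most $\ell$, whose summands are all equivalent. In particular, it is a quotient of a module induced from a simple $\mathfrak g$-module.*
2. *Every simple $\mathfrak g$-module, given a parity, embeds in at least one and at most $\ell$ simple $\mathfrak s$-modules.*
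3. *The relation $\sim$ on simple $\mathfrak s$-modules is an equivalence relation. Taking $\mathfrak g$-socles gives a bijection between its classes and the classes of simple $\mathfrak g$-modules.*

Now suppose $\mathfrak g=\operatorname{Lie}G$ for a connected linear algebraic group $G$. Call a $\mathfrak g$-module *rational* if it is a union of finite-dimensional $G$-modules. A *Harish-Chandra (HC) bimodule* is a finitely generated $U(\mathfrak g)$-bimodule that is rational for the adjoint action.

**Theorem C.** *Let $P$ be a primitive ideal of $U(\mathfrak g)$, and let $Q$ be the Goldie quotient ring of $A=U(\mathfrak g)/P$. The $Q$-bimodules $X\otimes_AQ$, with $X$ an HC $A$-bimodule, form a finite tensor category $\mathcal C_P$.*

For semisimple $\mathfrak g$, such categories are understood through cells and W-algebras [LO]. Our proof is elementary and applies to every $G$.

Theorem A also holds with $E$ and $F$ restricted to rational modules. We call the resulting equivalence classes *$G$-classes*. Assume that $\mathfrak s_1$ is rational. This can be arranged for every classical simple Lie superalgebra, and $\mathfrak s_1=0$ is allowed. A simple $\mathfrak s$-module *lies over* the $G$-class of its simple $\mathfrak g$-submodules.

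Let $L$ be a simple $\mathfrak g$-module with annihilator $P$. Let $R$ be the ring of ad-rational elements of $\operatorname{End}_k(L)$. Let $\mathcal M(L)$ be the category of $\mathfrak s$-modules that are, over $\mathfrak g$, subquotients of some $E\otimes L$ with $E$ rational. Let $\overline{\mathcal M}(L)$ be its quotient by the modules of GK dimension smaller than that of $L$.

**Theorem D.** *The localization $\Delta=R\otimes_AQ$ is a simple artinian ring, finite over $Q$. The category $\overline{\mathcal M}(L)$ is equivalent to the category $\mathcal H(\Delta)$ of graded $U(\mathfrak s)$-$\Delta$-bimodules that are, as $U(\mathfrak g)$-$\Delta$-bimodules, subquotients of some $E\otimes\Delta$ with $E$ rational. The simple $\mathfrak s$-modules lying over the $G$-class of $L$ correspond bijectively to the simple objects of $\mathcal H(\Delta)$.*

Thus these simple supermodules, and their extensions in $\overline{\mathcal M}(L)$, depend on $L$ only through $P$ and the finite ring extension $Q\subset\Delta$. The equivalence is modelled on those of [BG], [MiS] and [MaS].

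### Method

We compare two invariants of a module $M$: its multiplicity, and the rank of the bimodule of ad-rational maps $L\to M$. The first is additive and the second is subadditive. Both are multiplied by $\dim E$ under tensoring with $E$. We show that their ratio attains a maximum, which forces it to be constant on subquotients of $E\otimes L$.

Related extremal arguments occur in the theory of Hopf algebras and finite tensor categories [Sk], [CSZ]. The growth estimate in Section 3 is in the spirit of Joseph's and Gabber's proofs of Bernstein inequalities; see [KL].

## 2. Preliminaries

Write $U=U(\mathfrak g)$, with its standard filtration $U_j$. Simple $U$-modules have endomorphism ring $k$. The Goldie quotient ring of a primitive factor of $U$ has centre $k$. See [Di] for both facts.

### Growth

Write $d(M)$ for GK dimension. Fix $d$, and consider finitely generated modules with $d(M)\le d$. For a finite-dimensional generating subspace $M_0$, put
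$$e(M)=e_d(M)=\lim_{j\to\infty} d!\,j^{-d}\dim U_jM_0 .$$
This is a nonnegative integer independent of $M_0$. It is additive on exact sequences, vanishes exactly when $d(M)<d$, and satisfies $e(E\otimes M)=\dim E\cdot e(M)$; see [KL], [CCM, §2].

Call $M$ *small* if $e(M)=0$, and let $tM$ be the largest small submodule of $M$. Call $M$ *pure* if $tM=0$. Call it *critical* if it is nonzero and pure and all its proper quotients are small.

Every pure module has a finite filtration with critical factors. Indeed, among the nonzero submodules of least multiplicity, a maximal one is critical and has pure quotient.

**Lemma 2.1.** *Let $L$ be simple with $d(L)=d$.*

1. *If $M$ is pure, so is $E\otimes M$.*
2. *The module $F\otimes L$ has no nonzero small quotient.*
3. *If $M$ is critical, the image of any nonzero map $F\otimes L\to M$ is simple and equals $\operatorname{soc}M$.*

*Proof.* Parts (1) and (2) follow by adjunction, since tensoring preserves smallness. In (3), each proper quotient of the image is small, hence zero by (2). Any two nonzero submodules of a critical module intersect, so the image is the whole socle. ∎

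### Bimodules

From here through Section 4, $\mathfrak g=\operatorname{Lie}G$ with $G$ connected, and $E,F$ are rational. Every $\mathfrak g$-submodule of a rational module is $G$-stable.

For a bimodule $X$, give $E\otimes X$ the diagonal left action and the right action on $X$. If $X_0\subset X$ is ad-stable, then $U_jX_0=X_0U_j$. Hence the HC bimodules are the quotients of the bimodules $E\otimes U$, and they are noetherian on each side.

Suppose $X=UX_0$ is an HC bimodule, with $X_0$ finite-dimensional and ad-stable, and the left action factors through a quotient $A'$ of $U$. Restriction to $X_0$ gives an embedding of bimodules
$$\operatorname{Hom}_{A'}(X,A')\hookrightarrow X_0^*\otimes A'. \tag{2.1}$$
Here Hom denotes left-linear maps, with $(u\beta u')(x)=\beta(xu)u'$. So this dual is again HC.

We use three standard facts from [KL].

* For a bimodule finitely generated on each side, the factors of $U$ by its left and right annihilators have the same GK dimension.
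* A proper factor of a prime factor ring $A$ of $U$ has smaller GK dimension than $A$.
* Finitely generated torsion $A$-modules have dimension less than $d(A)$, and nonzero torsion-free ones have dimension $d(A)$.

**Lemma 2.2.** *Let $A',A$ be prime factors of $U$ of equal GK dimension, with Goldie quotient rings $Q',Q$. Let $X$ be an HC $A'$-$A$-bimodule. Its left and right torsion submodules coincide, and are killed on each side by a nonzero ideal. Moreover,*
$$Q'\otimes_{A'}X=Q'\otimes_{A'}X\otimes_AQ=X\otimes_AQ.$$

*Proof.* The left torsion submodule is finitely generated on the right, so it has nonzero left annihilator. By the facts above, its right annihilator is nonzero too, and so it is right torsion. The converse is symmetric.

A regular element of $A'$ therefore acts injectively on $X\otimes_AQ$. This right $Q$-module has finite length, so the action is bijective. The same holds with the sides exchanged. ∎

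## 3. Proof of Theorem C

Fix a finite-dimensional subspace $V\subset k[G]$ that generates $k[G]$ and contains $1$ and the matrix coefficients of the adjoint representation. Let $V^m$ be the span of products of $m$ elements of $V$. Regard $U$ as the algebra of left-invariant differential operators on $G$.

**Lemma 3.1.** *There is an integer $\kappa$ such that, for every $m$ and every nonzero $f\in V^m$, some $u\in U_{\kappa m}$ has $(uf)(1)\ne0$.*

*Proof.* The group $G$ is generated by subgroups isomorphic to $\mathbb G_a$ or $\mathbb G_m$, so it is a finite product of such subgroups [Bo, 2.2]. This gives a surjective morphism of varieties $\mathbb G_a^p\times\mathbb G_m^q\to G$ preserving identity elements.

The pullback of $f$ is a nonzero Laurent polynomial with exponents $O(m)$. After multiplication by an invertible monomial, it is a polynomial of degree $O(m)$. It therefore vanishes at the identity to order $O(m)$, and the same is true of $f$. Finally, $U_j$ is dual to the space of $j$-jets at $1$. ∎

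**Step 1: the category.** Let $B\in\mathcal C_P$. By Lemma 2.2, $B=XQ=QX$ for an HC sub-bimodule $X\subset B$. So $B$ has finite length on both sides. The category is closed under subquotients, finite direct sums and $\otimes_Q$.

Let $B^\vee$ be the bimodule of left $Q$-linear maps $B\to Q$. Then $B^\vee=X^\vee Q$, where $X^\vee=\operatorname{Hom}_A(X,A)$. By (2.1), $B^\vee\in\mathcal C_P$. The other dual is treated symmetrically. Since $Q$ is semisimple, $\mathcal C_P$ is rigid.

The ring $Q$ is simple with centre $k$. Hence, for any $Q$-bimodule $W$ with $Q$-centralizer $W^Q$, the map $Q\otimes_kW^Q\to W$ is injective. Taking $W=B^\vee\otimes_QB'$ shows that $\operatorname{Hom}(B,B')$ is finite-dimensional. In particular, simple objects have endomorphism ring $k$. It remains to prove that $\mathcal C_P$ is finite.

**Step 2: matrix coefficients.** For $b\in B$ and $\beta\in B^\vee$, define $\langle b,\beta\rangle\in\operatorname{End}_k(Q)$ by
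$$\langle b,\beta\rangle(x)=\beta(bx).$$
Let $C(B)$ be the span of these maps. The space $\operatorname{End}_k(Q)$ has two commuting $Q$-bimodule structures, given by
$$\varphi\mapsto q_1\varphi(q_2\,\cdot\,)\qquad\text{and}\qquad\varphi\mapsto\varphi(\,\cdot\,q_1)q_2 .$$
Put $Q^e=Q\otimes Q^{\rm op}$. Then $B\otimes_kB^\vee\to C(B)$ is a surjection of $Q^e\otimes Q^e$-modules.

If $B_1,B_2$ are simple objects, then $B_1\otimes_kB_2^\vee$ is a simple $Q^e\otimes Q^e$-module, because $\operatorname{End}B_1=k$. So $C(B)$ has finite length, with composition factors of this form. We will bound this length independently of $B$.

Put $a=d(A)$ and $N=\langle X,X^\vee\rangle$. The enveloping algebra $U\otimes U^{\rm op}$ acts on $N$ by $\varphi\mapsto u\varphi(\cdot)u'$. Choose finite-dimensional ad-stable generating subspaces $X_0\subset X$ and $Y_0\subset X^\vee$. Then $N_0=\langle X_0,Y_0\rangle$ generates $N$, and $d(N)\le2a$. We claim that
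$$\operatorname{length}C(B)\le e_{2a}(N). \tag{3.1}$$

Let $C_i/C_{i-1}\cong B_1\otimes B_2^\vee$ be a factor in a composition series of $C(B)$. Choose $\varphi\in C_i$ mapping to a nonzero tensor $b\otimes\beta$. There are regular elements $s,s'\in A$ with $s\varphi(\cdot)s'\in N$. Thus $(N\cap C_i)/(N\cap C_{i-1})$ contains $Asb\otimes\beta s'A$, which has GK dimension $2a$. Additivity of multiplicity gives (3.1).

**Step 3: the uniform bound.** Let $A_j$ be the image of $U_j$, and put $N_n=(U\otimes U^{\rm op})_nN_0$. Choose $n_0$ so that $Y_0(X_0)\subset A_{n_0}$ and the matrix coefficients of $X_0$ lie in $V^{n_0}$. Let $n\ge n_0$ and $\varphi\in N_n$. Since $X_0U_j=U_jX_0$,
$$\varphi(A_j)\subset A_{j+2n}\qquad\text{for all }j. \tag{3.2}$$

We claim that $\varphi(A_{2\kappa n})=0$ implies $\varphi=0$. Write $\varphi=\sum_{i=1}^r\langle b_i,\beta_i\rangle$ with $b_i\in U_nX_0$ and $\beta_i\in X^\vee$. The function
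$$f(g)=\sum_i\beta_i(g\cdot b_i)$$
belongs to $V^{2n}\otimes A$. In Sweedler notation, with antipode $\iota$,
$$(uf)(1)=\sum_i\beta_i\big(\operatorname{ad}(u)b_i\big)=\sum u_{(1)}\varphi(\iota u_{(2)}).$$
This vanishes for $u\in U_{2\kappa n}$, so $f=0$ by Lemma 3.1. The identity $bu=\sum u_{(1)}\operatorname{ad}(\iota u_{(2)})b$ now gives $\varphi(A)=0$.

Put $\mathbf b=(b_i)\in B^r$. Right multiplication by a regular element of $A$ is injective, hence bijective, on the finite-length left $Q$-module $Q\mathbf bA$. So $\mathbf bQ\subset Q\mathbf bA$, and $\varphi(Q)=0$. This proves the claim.

Together with (3.2), the claim gives
$$\dim N_n\le\dim A_{2\kappa n}\cdot\dim A_{2(\kappa+1)n}\qquad(n\ge n_0).$$
Thus $e_{2a}(N)$ is bounded by a constant independent of $B$. By (3.1), so is the length of $C(B)$.

**Step 4: conclusion.** Choose $B_0$ with $C(B_0)$ of greatest length. For every $B$,
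$$C(B)\subset C(B\oplus B_0)=C(B_0).$$
Use the first bimodule structure on these spaces. Then $C(B_0)$ is a sum of quotients of $B_0$. Also, $B$ embeds in a finite direct sum of copies of $C(B)$ by $b\mapsto(\langle b,\beta_i\rangle)_i$, where the $\beta_i$ generate $B^\vee$ as a right module. Hence every object is a subquotient of some $B_0^{\,m}$.

A theorem of Gabber [De, 2.14] applies to a $k$-linear abelian category with objects of finite length and finite-dimensional Hom spaces. It says that if every object is a subquotient of a finite direct sum of copies of one object, then there is a projective generator. So $\mathcal C_P$ is equivalent to the category of finite-dimensional modules over a finite-dimensional algebra. ∎

## 4. A maximum principle

Fix a simple module $L$. Put $d=d(L)$, $P=\operatorname{Ann}L$, $A=U/P$ and $a=d(A)$, and let $Q$ be the Goldie quotient ring of $A$.

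For a finitely generated module $M$ with $d(M)\le d$, let $H(M)$ be the largest ad-rational submodule of $\operatorname{Hom}_k(L,M/tM)$. It is a $U$-$A$-bimodule and a union of HC bimodules. By adjunction and Lemma 2.1(1),
$$\operatorname{Hom}_{\operatorname{ad}\mathfrak g}(F,H(M))=\operatorname{Hom}_{\mathfrak g}(F\otimes L,M/tM),\qquad H(E\otimes M)=E\otimes H(M). \tag{4.1}$$

The functor $H$ is left exact. Indeed, let $0\to M'\to M\to M''\to0$ be exact. The kernel of $M/tM\to M''/tM''$ contains $M'/tM'$ with small quotient. By Lemma 2.1(2), any map from $F\otimes L$ to that kernel lands in $M'/tM'$.

The right $A$-module $H(M)$ is torsion-free. To see this, let $T$ be the right torsion submodule of an HC sub-bimodule. It is finitely generated on the left, so $TJ=0$ for a nonzero ideal $J$ of $A$. Then $TL=TJL=0$, so $T=0$.

Define
$$\Phi(M)=H(M)\otimes_AQ,\qquad h(M)=\operatorname{length}\Phi(M)_Q\in\mathbb N\cup\{\infty\}.$$
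Then
$$h(M)\le h(M')+h(M''),\qquad h(E\otimes M)=\dim E\cdot h(M). \tag{4.2}$$

Let $\Sigma$ be the set of isomorphism classes of simple quotients of the modules $F\otimes L$. Each $K\in\Sigma$ has $d(K)=d$ and $h(K)>0$. A nonzero HC sub-bimodule $Y\subset H(K)$ is faithful over $A$ on the right. Since $YL=K$, it is faithful over $U/\operatorname{Ann}K$ on the left. Therefore
$$d(U/\operatorname{Ann}K)=a\qquad(K\in\Sigma). \tag{4.3}$$
In particular, a member of $\Sigma$ killed by $P$ has annihilator exactly $P$. Let $\Sigma_P$ be the set of these members.

If $M$ is critical and $h(M)>0$, then Lemma 2.1(3) shows that $K=\operatorname{soc}M$ lies in $\Sigma$, with $h(M)=h(K)$ and $e(M)=e(K)$. Filtering by critical modules gives the following observation, for any $c>0$.

> **(4.4)** If $h(K)\le c\,e(K)$ for all $K\in\Sigma$ that are subquotients of $M$, then $h(M)\le c\,e(M)$.

**Proposition 4.1.** *The set $\Sigma_P$ is finite, and $h$ is finite on it.*

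*Proof.* The bimodule $W=\bigoplus_{K\in\Sigma_P}\Phi(K)$ is a union of objects of $\mathcal C_P$. We must show that it has finite length. By Theorem C, there are finitely many simple objects, and they have injective hulls of finite length. So it suffices to show that $\operatorname{Hom}(B,W)$ is finite-dimensional for each simple object $B$.

Fix a nonzero HC sub-bimodule $Y\subset B$, and put $Z=Y\otimes_AL$. This is a quotient of some $F\otimes L$, so $e(Z)$ is defined. For finitely many $K\in\Sigma_P$, take linearly independent morphisms
$$\varphi_{K,1},\dots,\varphi_{K,m_K}:B\to\Phi(K).$$
The elements $y\in Y$ with all $\varphi_{K,i}(y)\in H(K)$ form a sub-bimodule with torsion quotient. By Lemma 2.2, it contains $JY$ for some nonzero ideal $J$ of $A$.

Since $JYQ=B$, the maps
$$J\otimes_AZ\to K,\qquad j\otimes y\otimes v\mapsto\varphi_{K,i}(jy)v,$$
are linearly independent for each $K$. By Schur's lemma, together they give a surjection $J\otimes_AZ\to\bigoplus K^{m_K}$.

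The kernel of $J\otimes_AZ\to Z$ is killed by $J$, whereas $\bigoplus K^{m_K}$ has no nonzero submodule killed by $J$. So the surjection factors through $JZ$. Hence $\sum m_K\le e(Z)$, a bound depending only on $Y$. ∎

We can now define
$$c=\max_{K\in\Sigma_P}h(K)/e(K),\qquad 0<c<\infty .$$
To extend this bound to all of $\Sigma$, we twist by a generic element of $G$. Let $\mathbb K=k(G)$, and let $\gamma\in G(\mathbb K)$ be the generic point. For every factor ring $A'$ of $U$, it acts as an automorphism of $\mathbb K\otimes A'$.

**Lemma 4.2.** *Let $K$ be simple, and let $s$ be a regular element of $A'=U/\operatorname{Ann}K$. Then $\gamma(s)$ acts injectively on $\mathbb K\otimes K$.*

*Proof.* Let $T$ be the set of vectors killed by $\gamma(s')$ for some regular $s'\in A'$. By the Ore condition, $T$ is a $\mathbb K$-subspace stable under $\gamma(A')$. It is therefore a $\mathbb K\otimes A'$-submodule. Since $\operatorname{End}K=k$, the module $\mathbb K\otimes K$ is simple.

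Suppose $T\ne0$. Then $T=\mathbb K\otimes K$, so $\gamma(s')(1\otimes v)=0$ for some regular $s'$ and some nonzero $v\in K$. This says that the span $W$ of the orbit $G\cdot s'$ kills $v$. As $W$ is ad-stable,
$$WK=WUv=UWv=0.$$
This contradicts the faithfulness of $K$ over $A'$. ∎

**Proposition 4.3.** *We have $h(K)\le c\,e(K)$ for every $K\in\Sigma$.*

*Proof.* Let $A'=U/\operatorname{Ann}K$, with Goldie quotient ring $Q'$. By (4.3) and Lemma 2.2, $H(K)$ is torsion-free on both sides, and $\Phi(K)$ is a $Q'$-$Q$-bimodule.

Apply (2.1) to a nonzero HC sub-bimodule of $H(K)$. We obtain a nonzero sub-bimodule $X\subset E\otimes A'$ with $PX=0$. Replace $X$ and $E$ by direct sums of $r$ copies, where $r$ is the Goldie rank of $A'$. The right $Q'$-modules $XQ'$ and $(E\otimes Q')/XQ'$ are then free, of ranks $\rho\ge1$ and $n-\rho$, where $n=\dim E$.

Let $M=XK\subset E\otimes K$. This submodule is killed by $P$, so (4.4) gives
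$$h(M)\le c\,e(M). \tag{4.5}$$

Inside $E\otimes H(K)$ we have $XH(K)\subset H(M)$. Thus $\Phi(M)$ contains $(XQ')\Phi(K)$. Since $XQ'$ is a direct summand of $E\otimes Q'$, this right $Q$-module is isomorphic to $\Phi(K)^\rho$. Hence
$$h(M)\ge\rho\,h(K). \tag{4.6}$$

It remains to prove
$$e(M)\le\rho\,e(K), \tag{4.7}$$
since (4.5)–(4.7) imply the proposition.

Identify $E\otimes A'$ with $(A')^n$. Take the projection $(Q')^n\to(Q')^{n-\rho}$ with kernel $XQ'$, choose a section, and clear denominators. This gives matrices $\mu,\nu$ over $A'$ with
$$\mu X=0,\qquad\mu\nu=s\cdot1_{n-\rho},$$
where $s$ is regular. Let $\gamma_E\in GL_n(\mathbb K)$ be the action of $\gamma$ on $E$. Applying $\gamma$ to matrices entrywise, put
$$\hat\mu=\gamma(\mu)\gamma_E^{-1},\qquad\hat\nu=\gamma_E\,\gamma(\nu).$$
Since $X$ is $G$-stable, $\mathbb K\otimes X$ is spanned by the vectors $\gamma_E\gamma(x)$ with $x\in X$. So $\hat\mu$ kills $\mathbb K\otimes X$, and hence kills $\mathbb K\otimes M$. On the other hand, $\hat\mu\hat\nu=\gamma(s)\cdot1$ is injective by Lemma 4.2. Thus $\hat\nu$ induces a $\mathbb K$-linear injection
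$$(\mathbb K\otimes K)^{n-\rho}\hookrightarrow\mathbb K\otimes\big((E\otimes K)/M\big).$$
It raises the standard filtration degrees by a bounded amount. Comparing dimensions over $\mathbb K$ gives
$$(n-\rho)e(K)\le n\,e(K)-e(M),$$
which is (4.7). ∎

**Theorem 4.4.** *Every subquotient $M$ of every $E\otimes L$ satisfies $h(M)=c\,e(M)$. Consequently, on these modules, $\Phi$ is exact and kills precisely the small ones.*

*Proof.* Put $\delta(M)=c\,e(M)-h(M)$. By Proposition 4.3 and (4.4), $\delta$ is nonnegative. By (4.2), $\delta(M)\ge\delta(M')+\delta(M'')$ on short exact sequences. So the condition $\delta=0$ passes to subquotients. It is also preserved by tensoring.

Choose $K\in\Sigma_P$ attaining the maximum $c$. Then $\delta(K)=0$. Since $K$ is a quotient of some $F\otimes L$, adjunction embeds $L$ in $F^*\otimes K$. Hence $\delta$ vanishes on $L$, and on every subquotient of $E\otimes L$.

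So $h$ is finite and additive on these modules. The left exact functor $\Phi$ is therefore exact on them. ∎

## 5. Proof of Theorem A

For a subalgebra $\mathfrak a\subset\operatorname{Lie}G$, consider the following statement.

> $(*)_{\mathfrak a}$ Let $L$ be a simple $\mathfrak a$-module and $E$ a rational $G$-module. Let $M$ be a nonzero subquotient of $E\otimes L$, pure with respect to $d=d(L)$. Then $\operatorname{Hom}_{\mathfrak a}(F\otimes L,M)\ne0$ for some rational $G$-module $F$.

It holds for $\mathfrak a=\operatorname{Lie}G$ by Theorem 4.4. Applying Lemma 2.1(3) to a filtration with critical factors, we see that it implies:

> $(**)_{\mathfrak a}$ Each such $E\otimes L$ has a finite filtration whose factors are small or are simple quotients of modules $F\otimes L$, with $F$ rational.

Conversely, $(**)_{\mathfrak a}$ implies $(*)_{\mathfrak a}$. The first nonzero term of the filtration induced on a pure subquotient cannot be small, so it is one of the simple factors.

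**Lemma 5.1.** *Let $\mathfrak a$ be an ideal of codimension one in a subalgebra $\mathfrak b\subset\operatorname{Lie}G$. Then $(*)_{\mathfrak b}$ implies $(*)_{\mathfrak a}$.*

*Proof.* Write $\mathfrak b=\mathfrak a\oplus kz$. For an $\mathfrak a$-module $M$, the induced module is $\operatorname{Ind}M=\bigoplus_{i\ge0}z^i\otimes M$. Its filtration by degree in $z$ is $\mathfrak a$-stable, with all factors isomorphic to $M$. Fix $L$ and $E$. We use the classical alternative that $L$ either induces irreducibly or extends.

*Case 1: $\operatorname{Ind}L$ is simple.* It has GK dimension $d+1$. Let $M$ be a nonzero pure subquotient of $E\otimes L$. Then $\operatorname{Ind}M$ is a subquotient of $E\otimes\operatorname{Ind}L$.

It is pure with respect to $d+1$. Indeed, if $w$ has leading coefficient $m\ne0$, then
$$\dim U_j(\mathfrak b)w\ge\sum_{i\le j}\dim U_i(\mathfrak a)m .$$
So $(*)_{\mathfrak b}$ gives a nonzero map $\operatorname{Ind}(F\otimes L)\cong F\otimes\operatorname{Ind}L\to\operatorname{Ind}M$. Its restriction to $F\otimes L$ is nonzero and has image of bounded degree. The coefficient of the top degree is a nonzero $\mathfrak a$-map $F\otimes L\to M$.

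*Case 2: $\operatorname{Ind}L$ is not simple.* Take a nonzero proper submodule, and let $p$ be the least degree of its nonzero elements. Then $p\ge1$. Its elements of degree at most $p$ are uniquely parametrized by $v\in L$ in the form
$$z^p\otimes v+z^{p-1}\otimes\theta(v)+\cdots .$$
Applying $x\in\mathfrak a$ gives $\theta(xv)-x\theta(v)=-p[z,x]v$. So $L$ becomes a simple $\mathfrak b$-module if $z$ acts by $-\theta/p$.

A $\mathfrak b$-module finitely generated over $\mathfrak a$ has the same GK dimension over both algebras, because $z$ raises the $\mathfrak a$-filtration degree by a bounded amount. By $(**)_{\mathfrak b}$, the module $E\otimes L$ is therefore filtered by small modules and by simple $\mathfrak b$-quotients $T$ of modules $F\otimes L$.

For such a $T$, choose a simple $\mathfrak a$-quotient $\pi:T\to K$. Then $K$ is a quotient of $F\otimes L$, so $e(K)>0$. Define
$$T_i=\{w\in T:\pi(z^jw)=0\text{ for }0\le j<i\}.$$
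These are $\mathfrak a$-submodules, and $w\mapsto\pi(z^iw)$ is an $\mathfrak a$-linear embedding $T_i/T_{i+1}\hookrightarrow K$. Since $e(T)$ is finite, $T_i=T_{i+1}$ for some $i\ge1$. Then $T_i$ is a proper $\mathfrak b$-submodule, so it is zero.

Thus $T$ has finite length over $\mathfrak a$, with all factors isomorphic to $K$. This gives the filtration required in $(**)_{\mathfrak a}$ for $E\otimes L$. ∎

*Proof of Theorem A.* Let $\mathfrak g$ and $E$ be arbitrary. By Ado's theorem, $E$ is a summand of a faithful finite-dimensional module $E'$. Let $G$ be the smallest algebraic subgroup of $GL(E')$ whose Lie algebra contains $\mathfrak g$. It is connected and preserves $E$. By Chevalley's theorem [Bo, 7.9],
$$[\operatorname{Lie}G,\operatorname{Lie}G]=[\mathfrak g,\mathfrak g].$$
So $\mathfrak g$ is reached from $\operatorname{Lie}G$ by a chain of ideals of codimension one. Lemma 5.1 gives $(*)_{\mathfrak g}$ and $(**)_{\mathfrak g}$. This proves (2).

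Every nonzero submodule of $E\otimes L$ is pure, so it contains a critical submodule. By $(*)_{\mathfrak g}$ and Lemma 2.1(3), it contains a simple submodule. Hence the socle is essential. If $K\subset E\otimes L$ is simple, then $L$ is a quotient of $E^*\otimes K$, so $e(K)\ge e(L)/\dim E$. This gives the bound in (1).

The relation $\sim$ is clearly reflexive and transitive. By $(*)_{\mathfrak g}$, any simple submodule $K$ of any $E\otimes L$ satisfies $K\sim L$. Now if $K\sim L$, then $L$ embeds in some $F^*\otimes K$, so $L\sim K$. By adjunction again, $K$ embeds in some $E\otimes L$. This proves (3). ∎

If $\mathfrak g=\operatorname{Lie}G$ and $E$ is rational, Theorem 4.4 applies directly and all the modules $F$ above can be taken rational. This justifies the definition of $G$-classes.

**Remark 5.2.** The socle of $E\otimes L$ is essential over every ground field, which is the generality of the question in [CCM]. In positive characteristic, simple modules are finite-dimensional.

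In characteristic zero, $L\otimes k'$ is semisimple for every finite extension $k'/k$. Each submodule of the noetherian module $L\otimes\bar k$ is defined over some such $k'$, so $L\otimes\bar k$ is semisimple of finite length. Hence $(E\otimes L)\otimes\bar k$ has an essential socle of finite length. Equivalently, every family of its submodules with zero intersection has a finite subfamily with zero intersection. This property descends to $E\otimes L$, because field extension commutes with intersections.

## 6. Proof of Theorem B

Let Ind and Coind denote induction and coinduction from $\mathfrak g$ to $\mathfrak s$, and put $\Lambda=\bigwedge\mathfrak s_1$, so that $\dim\Lambda=\ell$. Symmetrization gives $U(\mathfrak s)\cong\Lambda\otimes U$ as $U$-bimodules. So, over $\mathfrak g$,
$$\operatorname{Ind}M\cong\Lambda\otimes M,\qquad\operatorname{Coind}M\cong\Lambda^*\otimes M .$$
We assign parities to $\mathfrak g$-modules as needed.

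(1) A simple $\mathfrak s$-module $S$ is finitely generated over $U$, so it has a simple $\mathfrak g$-quotient $L_S$. By adjunction, $S$ embeds in $\operatorname{Coind}L_S\cong\Lambda^*\otimes L_S$. By Theorem A, its $\mathfrak g$-socle is essential, and all its simple $\mathfrak g$-submodules $K$ satisfy $K\sim L_S$. For each such $K$, the module $S$ is a quotient of $\operatorname{Ind}K$, so $e(K)\ge e(S)/\ell$. Hence the socle has length at most $\ell$.

(2) The simple $\mathfrak s$-modules containing $L$ are the simple quotients of $\operatorname{Ind}L$, so there is at least one. If $S_1,\dots,S_m$ are pairwise nonisomorphic ones, then $\operatorname{Ind}L$ maps onto their direct sum. Therefore
$$m\,e(L)\le\sum_i e(S_i)\le\ell\,e(L).$$

(3) By (1) and (2), it suffices to show that $S'\sim S$ if and only if $L_{S'}\sim L_S$.

If $S'$ is a quotient of $E\otimes S$, then $S$ embeds in $E^*\otimes S'$, and hence in $E^*\otimes\Lambda^*\otimes L_{S'}$. A simple $\mathfrak g$-submodule of $S$ is then equivalent to both $L_S$ and $L_{S'}$.

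Conversely, suppose $L_{S'}\sim L_S$, and let $K\subset S'$ be a simple $\mathfrak g$-submodule. Then $K$ is a quotient of some $F\otimes L_S$, and we obtain surjections
$$(\operatorname{Ind}F)\otimes S\cong\operatorname{Ind}(F\otimes S)\twoheadrightarrow\operatorname{Ind}K\twoheadrightarrow S'.$$
Since $\operatorname{Ind}F$ is finite-dimensional, $S'\sim S$. ∎

## 7. Proof of Theorem D

Return to the notation of Section 4, with $\mathfrak s_1$, $E$ and $F$ rational.

The ring $R=H(L)$ acts faithfully and simply on $L$, so it is prime. By Lemma 2.2, the regular elements of $A$ form an Ore set of regular elements in $R$. The localization $\Delta=\Phi(L)$ is prime. It lies in $\mathcal C_P$ by Proposition 4.1, so it has finite length over $Q$ on each side. Hence it is simple artinian.

For $M\in\mathcal M(L)$, the submodule $tM$ is graded. It is $\mathfrak s$-stable, since $\mathfrak s_1\cdot tM$ is a quotient of the small module $\mathfrak s_1\otimes tM$. Hence $H(M)$ is a graded $U(\mathfrak s)$-$R$-bimodule. By Theorem 4.4, $\Phi$ induces an exact faithful functor
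$$\Phi:\overline{\mathcal M}(L)\to\mathcal H(\Delta).$$

**Lemma 7.1.** *For $M\in\mathcal M(L)$, every ad-rational vector of $\Phi(M)$ belongs to $H(M)$.*

*Proof.* We may assume that $M$ is pure. Let $X\subset\Phi(M)$ be an HC sub-bimodule, and write it as a quotient of $F\otimes A$. The bimodule $X/(X\cap H(M))$ is right torsion and finitely generated on the left. So $XJ\subset H(M)$ for a nonzero ideal $J$ of $A$, and evaluation gives a map
$$X\otimes_AJ\otimes_AL\to M.$$

Let $Z$ be the kernel of the surjection $J\otimes_AL\to L$. It is killed by $J$. If the evaluation map were nonzero on the image of $X\otimes_AZ$, adjunction would give a nonzero map $Z\to F^*\otimes M$. By Theorem 4.4 and Lemma 2.1, its image would contain a member of $\Sigma$. This member would be an $A/J$-module, contradicting (4.3).

So evaluation factors through $X\otimes_AL$. This gives a bimodule map $\xi:X\to H(M)$ with $\xi(x)j=xj$ for all $j\in J$. Since $J$ contains a regular element, $\xi(x)=x$. ∎

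For graded $E$, put $T_E=\operatorname{Ind}(E\otimes L)$. It has no nonzero small quotient, and (4.1) gives $\Phi(T_E)=U(\mathfrak s)\otimes_U(E\otimes\Delta)$. By adjunction and Lemma 7.1,
$$
\begin{aligned}
\operatorname{Hom}_{\overline{\mathcal M}(L)}(T_E,M)
&=\operatorname{Hom}_{\operatorname{ad}\mathfrak g}(E,H(M))\\
&=\operatorname{Hom}_{\operatorname{ad}\mathfrak g}(E,\Phi(M))\\
&=\operatorname{Hom}_{\mathcal H(\Delta)}(\Phi(T_E),\Phi(M)).
\end{aligned}\tag{7.1}
$$

A sub-bimodule of $E\otimes\Delta$ is spanned over $\Delta$ by its intersection with $E\otimes R$. So every object of $\mathcal H(\Delta)$ is generated by finitely many rational vectors, and is a quotient of some $\Phi(T_E)$. An exact faithful functor reflects epimorphisms. By (7.1), every object of $\overline{\mathcal M}(L)$ is therefore a quotient of some $T_E$.

Thus objects of the two categories have presentations by the $T_E$ and the $\Phi(T_E)$, respectively. Exactness and (7.1) now show that $\Phi$ is fully faithful and essentially surjective.

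It remains to identify the simple objects. Represent a simple object of $\overline{\mathcal M}(L)$ by a pure module $M$. Any two nonzero $\mathfrak s$-submodules of $M$ intersect. By Theorem 4.4 and Lemma 2.1, each of them meets the $\mathfrak g$-socle of $M$, which has finite length. So the intersection of all of them is nonzero. It is a simple $\mathfrak s$-module $S$ with $M/S$ small, and it lies over the $G$-class of $L$.

Conversely, a simple $\mathfrak s$-module lying over this class is a quotient of some $T_E$ and has GK dimension $d$. Nonisomorphic simple modules of dimension $d$ remain simple and nonisomorphic in the quotient category. This proves Theorem D. ∎

## 8. Two consequences

The first consequence locates the failure of finite length found by Stafford: it occurs only over factor rings of smaller GK dimension.

**Corollary 8.1.** *Let $\mathfrak g=\operatorname{Lie}G$, let $L$ be simple, and let $E$ be rational. Every subquotient $N$ of $E\otimes L$ with $d(N)<d(L)$ satisfies*
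$$d(U/\operatorname{Ann}N)<d(U/\operatorname{Ann}L).$$

*Proof.* Write $N=M_1/M_2$ with $M_2\subset M_1\subset E\otimes L$. A finite-dimensional ad-stable subspace $F\subset H(M_2)$ spans $\Phi(M_2)$ over $Q$. By Theorem 4.4, the resulting map $\alpha:F\otimes L\to M_2$ has small cokernel. So we may assume that $M_2=\operatorname{im}\alpha$.

Ad-rational maps between modules of the form $E\otimes L$ are matrices over $R$. Since $\Delta$ is semisimple, there is a right $\Delta$-linear map $\sigma:E\otimes\Delta\to F\otimes\Delta$ with $\alpha\sigma\alpha=\alpha$. Let $I$ be the left ideal of those $u\in U$ for which $u\sigma$ has entries in $R$. Then $U/I$ embeds in a finite direct sum of copies of $F\otimes(\Delta/R)$. As $\Delta/R$ is a torsion left $A$-module, $d(U/I)<a$.

For $u\in I$, the matrix $\pi=u-\alpha(u\sigma)$ has entries in $R$ and satisfies $\pi\alpha=0$. It generates a finite-dimensional ad-module $W$ of operators on $E\otimes L$, all of which kill $M_2$. The evaluation map $W\otimes N\to E\otimes L$ is zero, because its source is small and its target is pure. Hence $\pi M_1=0$, and so $uM_1\subset M_2$. Thus $I\subset\operatorname{Ann}N$. ∎

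Letzter [Le, 6.7] bounded the number of simple highest weight subquotients of the injective hull of a simple module. Finiteness holds over every class of simple modules.

**Corollary 8.2.** *Suppose $G$ is reductive and $\mathfrak s_1$ is rational; for example, let $\mathfrak s$ be classical simple. Let $S$ be a simple $\mathfrak s$-module, and let $\mathcal K$ be any $G$-class. Up to isomorphism, only finitely many simple subquotients of the injective hull of $S$ lie over $\mathcal K$.*

*Proof.* The injective hull embeds in $\operatorname{Coind}I_0\cong\Lambda^*\otimes I_0$, where $I_0$ is the injective hull of $L_S$ over $\mathfrak g$. By the Artin–Rees property of centrally generated ideals, the kernel of the central character of $L_S$ acts locally nilpotently on $I_0$.

By Kostant's theorem [Ko], tensoring with a fixed finite-dimensional module takes one central character to a finite set of generalized central characters. So the simple $\mathfrak g$-subquotients of $\Lambda^*\otimes I_0$ have only finitely many central characters. Each central character belongs to finitely many primitive ideals [Di]. By Proposition 4.1, each primitive ideal is the annihilator of finitely many members of $\mathcal K$. By Theorem B(2), each of those members embeds in finitely many simple $\mathfrak s$-modules. ∎
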